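# On the approximation property in spaces close to Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $d_n(X)$ be the largest distance from a subspace of $X$ of dimension at most $n$ to Euclidean space. We prove that $X$ has the approximation property if $d_n(X)=O(\log^*n\cdot\log\log^*n)$, and that this becomes false when the second factor is raised to any power greater than 1. The counterexamples are twisted Hilbert spaces. In particular $d_n(X)=o(\log n)$ does not imply the approximation property, which answers a question of Johnson and Szankowski.

## §0. Introduction.

For a Banach space $X$ put
$$d_n(X)=\sup\{d(E,\ell_2^{\dim E}) : E\subseteq X,\ \dim E\le n\},$$
where $d$ is the Banach–Mazur distance. This sequence is bounded exactly when $X$ is isomorphic to a Hilbert space. We ask how fast it may grow if $X$ is still forced to have the approximation property (AP).

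The AP fails in general [E]. It fails for some subspaces of $\ell_p$, $p\neq2$ (see [S]), and for some asymptotically Hilbertian spaces [CGJ]. On the other hand, Johnson [J] constructed non-Hilbertian spaces all of whose subspaces have the AP, and Pisier [P] proved the AP for weak Hilbert spaces. Johnson and Szankowski [JS] showed that $X$ has the AP if $d_n(X)$ grows sufficiently slowly, at a rate defined through towers of exponentials. They asked whether $d_n(X)=o(\log n)$ is enough. We show that it is not, and locate the critical rate.

Let $\tau(0)=1$, $\tau(t+1)=2^{\tau(t)}$ and $\log^*n=\min\{t:\tau(t)\ge n\}$. Throughout, $f:\{0,1,2,\dots\}\to[1,\infty)$ is nondecreasing.

**Theorem A.** *Suppose that $d_n(X)\le f(\log^*n)$ for all $n$. If $X$ fails the AP, then there is $C<\infty$ such that*
$$\sum_{t=1}^m\frac1{f(t)}\le C\,f(4+\log^*m)^2\quad\text{for all }m.$$
*In particular, if $d_n(X)=O(\log^*n\cdot\log\log^*n)$, then every subspace of $X$ has the AP.*

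**Theorem B.** *Suppose that $\sum_t1/f(t)<\infty$. Then there is a Banach space $X$ with a subspace $Y$ such that*

a) *$Y$ and $X/Y$ are isomorphic to $\ell_2$,*

b) *$d_n(X)=O(f(\log^*n))$,*

c) *$X$ fails the compact approximation property, and hence the AP.*

Thus growth governed by $f(t)\sim t\log t$ forces the AP, while growth governed by $t(\log t)^{1+\varepsilon}$ does not. The theorems leave a gap only when $\sum1/f(t)$ diverges extremely slowly; see Problem 1.

A space satisfying a) is called a *twisted Hilbert space*. The first non-Hilbertian examples are due to Enflo, Lindenstrauss and Pisier [ELP] and to Kalton and Peck [KP]. To our knowledge it was not known whether such a space can fail the AP.

The averaging in §1 is in the spirit of a device of Odell [O, Lemma 1.7 and Sublemma 1.8], which the averaging in §2 also resembles. Cutting a vector sharply at one place leaves an overlap term which need not be small. A gradual cutoff is an average of many sharp ones, so it leaves only the average of the overlaps, and this can be small. In §1 we cut with projections onto a rapidly growing sequence of subspaces, and control the overlaps by martingale differences. In §2 we cut the coefficients of a vector with respect to a very redundant frame, according to their size.

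Averages of projections were used for approximation problems in [LT2], [J] and [JS]. The overlap estimate in Lemma 2.2 is a truncated form of the basic inequality of [KP], and the passage from a nonlinear map to a twisted sum also follows [KP]. The comparison of traces at the end of §2 is Enflo's method [E].

All spaces are real, and undefined terms are as in [LT1]. We prove Theorem A in §1 and Theorem B in §2, and list some questions in §3.

## §1. The proof of Theorem A.

We first record two standard local facts, with the constants we need.

**Lemma 1.1.** *Let $n\in\mathbb N$.*

a) *Every subspace $G\subseteq X$ with $\dim G\le n$ is the range of a projection of norm at most $2d_{n+5^n}(X)$.*

b) *$d_n(X^*)\le2d_{5^n}(X)$.*

*Proof.* a) Put $d=d_{n+5^n}(X)$. Let $(\psi_k)_{k\le N}$, $N\le5^n$, be a $\frac12$-net in the unit sphere of $G^*$, so that $\|g\|\le2\max_k|\psi_k(g)|$ on $G$. Let $Z_0\subseteq\ell_1^N(X)$ consist of those $(y_k)$ for which $R=\sum_k\psi_k(\cdot)y_k$ maps $G$ into $G$. For such $(y_k)$ there is a projection $Q$ of $G+[y_k]_{k\le N}$ onto $G$ with $\|Q\|\le d$. Hence
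$$|\operatorname{tr}R|=\Big|\sum_k\psi_k(Qy_k)\Big|\le d\sum_k\|y_k\|.$$
By Hahn–Banach there are $\chi_k\in X^*$ with $\|\chi_k\|\le d$ and $\sum\chi_k(y_k)=\operatorname{tr}R$ on $Z_0$.

Taking $y_k=a_ky$ shows that $\sum a_k\psi_k=0$ implies $\sum a_k\chi_k=0$. So there is a linear map $P:X\to G$ with $\psi_kP=\chi_k$ for all $k$, and $\|P\|\le2d$. Taking $y_k=g\in G$ for one $k$ and $0$ for the others gives $\chi_k(g)=\psi_k(g)$. Thus $Pg=g$.

b) Let $V\subseteq X^*$ with $\dim V\le n$. Choose a $\frac12$-net of at most $5^n$ points in its sphere, and an almost norming unit vector of $X$ for each point. If $F$ is the span of these vectors, restriction is a $(2+\varepsilon)$-isomorphism of $V$ into $F^*$. ∎

The martingales below are adapted to increasing sequences of finite partitions. We write $\Delta z_t=z_t-z_{t-1}$ and $\|z\|_2=(\mathbb E\|z\|^2)^{1/2}$. The next lemma contains the gradual cutoff.

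**Lemma 1.2.** *Suppose that $X$ fails the AP and $d_n(X)\le f(\log^*n)$ for all $n$. Then there are $c>0$, $s\in\mathbb N$ and martingales $(x_t)_{t\ge0}$, $(\varphi_t)_{t\ge0}$ in the unit balls of $X$ and $X^*$ such that for every $m$,*
$$\sum_{t=0}^{m-1}\frac1{f(s+2t+2)}\le\frac4c\sum_{t=1}^m\|\Delta\varphi_t\|_2\,\|\Delta x_t\|_2 .\tag{1.1}$$

*Proof.* By Grothendieck's criterion [LT1, Theorem 1.e.4], some element of $X^*\hat\otimes_\pi X$ has nonzero trace and defines the zero operator. After normalizing, we obtain a probability on $\mathbb N$ charging every point, and random variables $x$, $\varphi$ in the unit balls of $X$, $X^*$, such that
$$\mathbb E\,\varphi(x)=c>0,\qquad \mathbb E\,\varphi(Ax)=0\ \text{ for every finite rank operator }A.\tag{1.2}$$

Let $\mathcal F_0$ be a partition of $\mathbb N$ into finitely many singletons and one set of probability at most $c/8$. Choose $s$ so large that $\mathcal F_0$ has at most $\tau(s)$ atoms and, for all $n\ge\tau(s)$,
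$$n+5^n\le2^{2^n},\qquad n\Big(1+\frac{32}{c}\sqrt{n+5^n}\Big)^n\le2^{2^n}.\tag{1.3}$$

Suppose that $\mathcal F_t$ has been defined and has at most $n=\tau(s+2t)$ atoms. Put $x_t=\mathbb E(x|\mathcal F_t)$ and $\varphi_t=\mathbb E(\varphi|\mathcal F_t)$. Lemma 1.1 gives a projection $P_t$ onto the span of the values of $x_t$ with $\|P_t\|\le2d_{n+5^n}(X)$. By (1.3),
$$\|P_t\|\le2f(s+2t+2).\tag{1.4}$$
Also $\|P_t\|\le2\sqrt{n+5^n}$ by John's theorem. The image of the unit ball under $P_t$ is covered by $(1+16\|P_t\|/c)^n$ balls of radius $c/8$. So by (1.3) there is a refinement $\mathcal F_{t+1}$ of $\mathcal F_t$, with at most $\tau(s+2t+2)$ atoms, on each of which $P_tx$ oscillates by at most $c/4$. This completes the induction, and we have
$$\mathbb E\|x-x_t\|\le c/4,\qquad \|P_t(x-x_{t+1})\|\le c/4.\tag{1.5}$$

The sharp cut by $P_t$ gives
$$P_tx=x_t+P_t\Delta x_{t+1}+P_t(x-x_{t+1}).$$
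The middle term is the overlap. Since $P_t$ is a fixed operator and $\Delta x_{t+1}$ is a martingale difference,
$$a_t:=\mathbb E\,\varphi(P_t\Delta x_{t+1})=\mathbb E\langle\Delta\varphi_{t+1},P_t\Delta x_{t+1}\rangle.$$
By (1.2) and (1.5), the other two terms together contribute at least $c/2$ to $\mathbb E\,\varphi(P_tx)$.

Let $\sigma$ be the left side of (1.1). Put $\mu_t=1/(\sigma f(s+2t+2))$, so that $\sum_{t<m}\mu_t=1$, and form the gradual cutoff $S=\sum_{t<m}\mu_tP_t$. Then by (1.2) and (1.4),
$$0=\mathbb E\,\varphi(Sx)\ge\frac c2-\sum_{t<m}\mu_t|a_t|\ge\frac c2-\frac2\sigma\sum_{t=1}^m\|\Delta\varphi_t\|_2\|\Delta x_t\|_2 .$$
This is (1.1). ∎

It remains to see that the sum of the overlaps grows very slowly. The bound must depend only on the length of the martingale, and not on the huge number of atoms.

**Sublemma 1.3.** *Let $m\ge6$ and $N=2^{2^m}$. If $(z_t)_{t=0}^m$ is a martingale in the unit ball of a Banach space $Z$, then*
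$$\Big(\sum_{t=1}^m\|\Delta z_t\|_2^2\Big)^{1/2}\le10\,d_N(Z).$$

*Proof.* Put $d=d_N(Z)$. The left side is at most $2\sqrt m$, so we may assume $d\le\sqrt m$. Let $r=m^3$. The rooted $r$-ary tree of height $m$ has at most $2r^m\le N$ vertices.

We label its vertices randomly by atoms of the partitions $(\mathcal F_t)$ to which the martingale is adapted. The root receives an atom of $\mathcal F_0$, chosen according to the underlying probability. If a vertex of level $t$ has label $A$, its children receive independent atoms of $\mathcal F_{t+1}$, chosen according to the probability conditioned on $A$.

For a vertex $\nu$ of level $t$, let $z(\nu)$ be the value of $z_t$ on its label. Let $\delta(\nu)$ be $z(\nu)$ minus the value at the parent of $\nu$. If $\nu$ is not a leaf, let $e(\nu)$ be the mean of $\delta$ over the children of $\nu$.

Given the label of $\nu$, the vector $e(\nu)$ is the mean of $r$ independent centered vectors of norm at most 2. Any $r$ vectors span a space which is $d$-isomorphic to a Euclidean space. Symmetrization therefore gives
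$$\|e(\nu)\|_2\le4d/\sqrt r\le4/m .$$

Choose a branch $\nu_0,\dots,\nu_m$ uniformly and independently of the labels. Then $(z(\nu_t))_t$ has the same distribution as $(z_t)_t$. Conditionally on all the labels, the vectors
$$D_t=\delta(\nu_t)-e(\nu_{t-1})$$
are martingale differences in a subspace of dimension at most $N$. Using orthogonality in a Euclidean norm on that subspace, and then integrating over the labels, we get
$$\Big(\sum_t\|D_t\|_2^2\Big)^{1/2}\le d\,\Big\|\sum_tD_t\Big\|_2\le d\Big(2+m\cdot\frac4m\Big)=6d.$$
Hence $(\sum_t\|\Delta z_t\|_2^2)^{1/2}\le6d+4/\sqrt m\le10d$. ∎

*Completion of the proof of Theorem A.* It suffices to consider $m\ge6$. For $N=2^{2^m}$ we have $5^N\le2^{2^N}$, so $\log^*(5^N)\le4+\log^*m$. By Lemma 1.1 b), both $d_N(X)$ and $\frac12d_N(X^*)$ are at most $f(4+\log^*m)$. Lemma 1.2, the Cauchy–Schwarz inequality and Sublemma 1.3 give
$$\sum_{t=0}^{m-1}\frac1{f(s+2t+2)}\le\frac{800}{c}\,f(4+\log^*m)^2 .$$
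As $f\ge1$ is nondecreasing, $\sum_{t=1}^m1/f(t)$ is at most $s+1$ plus twice the left side. This proves the first assertion.

For the second, take $f(t)=K(t+2)\log(t+2)$ with $K$ large. Then $\sum_{t\le m}1/f(t)$ has order $\log\log m$, which is not $O(f(4+\log^*m)^2)$. So $X$ has the AP. The hypothesis passes to subspaces. ∎

## §2. The proof of Theorem B.

For $t\ge1$ put
$$L_t=\min(f(t),t^2),\qquad k_t=\tau(t+2),\qquad N_t=2^{8k_t},\qquad H_t=\ell_2^{N_t}.$$
Then $(L_t)$ is nondecreasing and $\sum1/L_t<\infty$. Also $k_1=16$ and $k_{t+1}=2^{k_t}$. Since $t^2\tau(t)\le\tau(t)^3\le\tau(t+2)$,
$$L_t/k_t\le1/\tau(t).\tag{2.1}$$
Euclidean norms are denoted by $|\cdot|$.

We first link $H_t$ to the much larger space $H_{t+1}$. When $t$ is fixed we write $k=k_t$, $N=N_t$, $M=N_{t+1}$, and let $(e_a)_{a\le M}$ be the unit vector basis of $H_{t+1}$. The next lemma is the usual random construction of a balanced linear code.

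**Lemma 2.1.** *There are vectors $v_a,w_a\in H_t$ $(a\le M)$, all of whose coordinates are $\pm N^{-1/2}$, such that*

a) *$|\langle v_a,v_b\rangle|\le8^{-k}$ for $a\ne b$, and $|\langle w_a,v_b\rangle|\le8^{-k}$ for all $a,b$,*

b) *for every bilinear form $B$ on $H_t$,*
$$\frac1M\sum_aB(v_a,v_a)=\frac1M\sum_aB(w_a,w_a)=\frac{\operatorname{tr}B}N .$$

*Proof.* Identify the index set with $\mathbb F_2^r$, where $2^r=M$. Choose $\xi_1,\dots,\xi_N\in\mathbb F_2^r$ and signs $\sigma_1,\dots,\sigma_N$ uniformly and independently. Put
$$v_a(i)=N^{-1/2}(-1)^{a\cdot\xi_i},\qquad w_a(i)=\sigma_iv_a(i).$$
The inner products in a) depend only on $a+b$, so there are fewer than $2M$ of them. Each is a mean of $N$ independent symmetric signs. By Hoeffding's inequality its modulus exceeds $8^{-k}$ with probability at most $2\exp(-4^k/2)$.

Since $M=2^{8\cdot2^k}$ and $k\ge16$, we have $4M\exp(-4^k/2)+N^2/M<1$. So for some choice a) holds and the $\xi_i$ are distinct. Then b) follows from the orthogonality of characters. ∎

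If $A$ is a set of at most $8^k$ indices, the Gram matrix of $(v_a)_{a\in A}$ has norm at most 2. Thus
$$\sum_{a\in A}\langle x,v_a\rangle^2\le2|x|^2,\qquad\Big|\sum_{a\in A}g_av_a\Big|^2\le2\sum_{a\in A}g_a^2.\tag{2.2}$$

For $x\in H_t$, $g=\sum g_ae_a\in H_{t+1}$ and $1\le j\le k$, define the sharp cutoffs
$$C_jx=\sum_{|\langle x,v_a\rangle|>2^{-j}|x|}\langle x,v_a\rangle e_a,\qquad C_j'g=\sum_{|g_a|>2^{-j}|g|}g_av_a,$$
and the gradual cutoffs
$$\Gamma_t=\frac1k\sum_{j=1}^kC_j:H_t\to H_{t+1},\qquad\Gamma_t'=\frac1k\sum_{j=1}^kC_j':H_{t+1}\to H_t.$$
These maps are homogeneous but not linear. Averaging makes them almost adjoint to one another.

**Lemma 2.2.** *For $x\in H_t$ and $g\in H_{t+1}$ we have $|\Gamma_tx|\le\sqrt2|x|$, $|\Gamma_t'g|\le\sqrt2|g|$ and*
$$|\langle\Gamma_tx,g\rangle-\langle x,\Gamma_t'g\rangle|\le\frac6{k_t}|x||g|.$$

*Proof.* Let $|x|=|g|=1$ and $c_a=\langle x,v_a\rangle$. Fewer than $2\cdot4^k$ indices satisfy $|c_a|>2^{-k}$, since any $2\cdot4^k$ of them would violate (2.2). Fewer than $4^k$ indices satisfy $|g_a|>2^{-k}$. So (2.2) applies to the union $A$ of these two sets, and the two norm estimates follow.

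Let $p_a$ and $q_a$ be the larger and the smaller of $|c_a|$ and $|g_a|$. The overlap at the $j$th cut satisfies
$$|\langle C_jx,g\rangle-\langle x,C_j'g\rangle|\le\sum_{a:\ q_a\le2^{-j}<p_a}p_aq_a\le\sum_{a\in A:\ 2^{-j}<p_a}2^{-j}p_a .$$
The sum of the right side over $j$ is at most
$$2\sum_{a\in A}p_a^2\le2\sum_{a\in A}(c_a^2+g_a^2)\le6.$$
Divide by $k$. ∎

We now define the space. Let $H$ be the space of finitely supported sequences $x=(x_t)$, $x_t\in H_t$, with the norm of the $\ell_2$-sum. Define $\Omega:H\to H$ by
$$\Omega x=\sum_tL_t(\Gamma_tx_t+\Gamma_t'x_{t+1}).$$
Let $\Omega_{<s}$ and $\Omega_{\ge s}$ be the parts of this sum with $t<s$ and $t\ge s$. By Lemma 2.2, (2.1) and Cauchy–Schwarz,
$$|\Omega_{<s}x|\le3L_s|x|,\qquad|\langle\Omega_{\ge s}x,x'\rangle-\langle x,\Omega_{\ge s}x'\rangle|\le\frac{12}{\tau(s)}|x||x'|.\tag{2.3}$$
For $s=1$ the second inequality applies to $\Omega$ itself, with constant 6.

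The vectors $v_a,w_a\in H_t$ and $e_a\in H_{t+1}$ satisfy
$$\Omega v_a=L_te_a,\qquad\Omega e_a=L_tv_a,\qquad\Omega w_a=0.\tag{2.4}$$
Indeed, $\Gamma_tv_a=e_a$ and $\Gamma_tw_a=0$ by Lemma 2.1 a), and $\Gamma_t'e_a=v_a$ by definition. If $t>1$, then $\Gamma_{t-1}'$ annihilates $v_a$ and $w_a$, because their coordinates have modulus $2^{-4k_t}<2^{-k_{t-1}}$. Finally $\Gamma_{t+1}e_a=0$, because the inner products of $e_a$ with the frame chosen in $H_{t+1}$ have modulus $2^{-4k_{t+1}}<2^{-k_{t+1}}$.

For $z=(y,x)$ and $z'=(y',x')$ in $X_0=H\times H$ put
$$\rho(z)=|y-\Omega x|+|x|,\qquad\omega(z,z')=\langle y,x'\rangle-\langle x,y'\rangle,$$
$$\|z\|=\sup\{|\omega(z,z')|:\rho(z')\le1\}.$$
We have
$$\omega(z,z')=\langle y-\Omega x,x'\rangle-\langle x,y'-\Omega x'\rangle+\big(\langle\Omega x,x'\rangle-\langle x,\Omega x'\rangle\big),$$
so $\|z\|\le6\rho(z)$. Testing against $z'=(h,0)$ gives $|x|\le\|z\|$. Testing against $z'=(\Omega h,h)$ gives $|y-\Omega x|\le\|z\|+6|x|$. Hence $\|\cdot\|$ is a norm and
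$$\rho(z)/8\le\|z\|\le6\rho(z).\tag{2.5}$$

Let $X$ be the completion of $X_0$, and let $Y$ be the closure of $H\times\{0\}$. By (2.5), $Y$ is isomorphic to $\ell_2$. The distance from $(y,x)$ to $Y$ lies between $|x|$ and $6|x|$, so $X/Y$ is also isomorphic to $\ell_2$. This proves a) of Theorem B. It follows that $X$ is reflexive.

**Lemma 2.3.** *$d_n(X)=O(f(\log^*n))$.*

*Proof.* Let $n\ge2$ and $s=\log^*n$. By density it suffices to consider subspaces $E\subseteq X_0$ with $\dim E\le n$. Let $G\subseteq H$ be the set of second coordinates of elements of $E$, and let $(u_i)$ be an orthonormal basis of $G$. Define a linear map $R:G\to H$ by $Ru_i=\Omega_{\ge s}u_i$.

For $x=\sum\alpha_iu_i$, apply the second inequality of (2.3) to $x$ and to each $u_i$, with the same $x'$. The terms involving $\Omega_{\ge s}x'$ cancel, and we obtain
$$|\Omega_{\ge s}x-Rx|\le\frac{12}n\Big(|x|+\sum|\alpha_i|\Big)\le24|x|.$$
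Thus $|\Omega x-Rx|\le\Lambda|x|$ on $G$, where $\Lambda=3L_s+24$. The Euclidean norm
$$N(y,x)=\big(|y-Rx|^2+\Lambda^2|x|^2\big)^{1/2}$$
on $E$ satisfies $\rho\le3N$ and $N\le2\Lambda\rho$. By (2.5), the distance from $E$ to Euclidean space is at most $288\Lambda=O(f(s))$. ∎

For $h\in H$ write $Uh=(h,0)$ and $Vh=(0,h)$. Then $\rho(Uh)=|h|$, and $\rho(Vh)\le3L_t|h|$ if $h\in H_t$. For $z'\in X_0$, the functional $\omega(\cdot,z')$ extends to $X$ with norm at most $\rho(z')$. So every bounded operator $T$ on $X$ satisfies
$$|\omega(Tz,z')|\le6\|T\|\rho(z)\rho(z')\qquad(z,z'\in X_0).\tag{2.6}$$
Define a bilinear form on $H$, and its normalized traces, by
$$B_T(h,h')=\omega(TUh,Vh')-\omega(TVh,Uh'),\qquad\beta_t(T)=\frac{\operatorname{tr}(B_T|_{H_t\times H_t})}{2N_t}.$$
Since $B_I(h,h')=2\langle h,h'\rangle$, we have $\beta_t(I)=1$.

**Lemma 2.4.** *$|\beta_{t+1}(T)-\beta_t(T)|\le66\|T\|/L_t$ for all $t$ and $T$.*

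*Proof.* Write $L=L_t$, and put
$$z_a=L\,Ue_a+Vv_a,\qquad z_a'=L\,Uv_a+Ve_a.$$
By (2.4), $\rho(z_a)=\rho(z_a')=1$. Expanding gives
$$\omega(Tz_a,z_a')-\omega(Tz_a',z_a)=L\big(B_T(e_a,e_a)-B_T(v_a,v_a)\big)+D(v_a,e_a),\tag{2.7}$$
where $D$ is the bilinear form on $H_t\times H_{t+1}$ given by
$$D(v,e)=L^2\big(\omega(TUe,Uv)-\omega(TUv,Ue)\big)+\omega(TVv,Ve)-\omega(TVe,Vv).$$
By (2.6), the left side of (2.7) has modulus at most $12\|T\|$, and
$$|D(v,e)|\le120L_{t+1}^2\|T\|\,|v||e|.$$

Let $(u_i)_{i\le N}$ be the unit vector basis of $H_t$. Then
$$\frac1M\sum_aD(v_a,e_a)=\sum_{i\le N}D\Big(u_i,\frac1M\sum_av_a(i)e_a\Big),$$
and each second argument on the right has norm $(MN)^{-1/2}$. So this average has modulus at most $120L_{t+1}^2\sqrt{N/M}\,\|T\|$. Moreover
$$L_{t+1}^2\sqrt{N/M}\le k_{t+1}^6\,2^{-4k_{t+1}}\le1.$$
Averaging (2.7) over $a$ and using Lemma 2.1 b), we obtain
$$2L\,|\beta_{t+1}(T)-\beta_t(T)|\le132\|T\|.\qquad∎$$

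*Completion of the proof of Theorem B.* Only c) remains. Each $\beta_t$ is given by an element of $X^*\otimes X$. Since $X$ is reflexive, the dual of $X^*\hat\otimes_\pi X$ is isometrically the space of operators on $X$. By Lemma 2.4 and $\sum1/L_t<\infty$, the sequence $(\beta_t)$ converges in $X^*\hat\otimes_\pi X$ to some $\beta$. As a functional on operators, $\beta$ is continuous for uniform convergence on compact sets [LT1, Proposition 1.e.3], and $\beta(I)=1$.

Let $T$ be compact. By (2.4), $\rho(Uw_a)=\rho(Vw_a)=1$. So by Lemma 2.1 b), for each $t$ there is $w^t\in H_t$ among the vectors $w_a$ with
$$2|\beta_t(T)|\le\|TUw^t\|+\|TVw^t\|.$$
The sequences $(Uw^t)$ and $(Vw^t)$ are bounded, and each functional $\omega(\cdot,z')$, $z'\in X_0$, vanishes on all but finitely many of their terms. These functionals form a norming subspace of $X^*$, which is dense by reflexivity. Hence both sequences are weakly null, and $\beta_t(T)\to0$.

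Thus $\beta$ vanishes on every compact operator but not on $I$. So $I$ is not a limit of compact operators uniformly on compact sets. ∎

## §3. Open Problems

The factor $f(4+\log^*m)^2$ in Theorem A comes only from Sublemma 1.3. If it could be removed, Theorem A would be the exact converse of Theorem B.

**Problem 1.** Suppose that $d_n(X)\le f(\log^*n)$ for all $n$ and $\sum1/f(t)=\infty$. Must $X$ have the AP?

The proof of Theorem A uses averages of projections, and gives no uniformly bounded sequence of projections.

**Problem 2.** If $X$ is separable and $d_n(X)=O(\log^*n)$, must $X$ have a finite dimensional decomposition?

A twisted Hilbert space of type 2 is isomorphic to a Hilbert space, by Maurey's extension theorem. So the spaces of §2 do not have type 2.

**Problem 3.** Is there a space of type 2 satisfying b) and c) of Theorem B?
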